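# Helicity is a topological invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1973 Arnold asked whether the helicity of an exact divergence-free vector field is preserved by volume-preserving homeomorphisms. Edtmair and Seyfaddini recently proved this for smooth fields without zeros. We prove it for all Lipschitz fields on all closed oriented three-manifolds, with no assumption on the zero set. On rational homology spheres we also show that the asymptotic linking number of almost every pair of orbits is preserved. The proof rests on a new formula that recovers helicity from the nonlinearity of the knot invariant $\Upsilon(t)$ near $t=0$.

## 1. Introduction

Three-manifolds are closed, connected, smooth and oriented, and $\mu$ denotes a smooth positive volume form. A bounded measurable vector field $X$ on $(M,\mu)$ is *exact* if $\omega=\iota_X\mu$ equals $d\alpha$ in the sense of distributions. Its *helicity* is
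$$\mathcal H(X)=\mathcal H(\omega)=\int_M\alpha\wedge\omega .$$
Exact forms are a closed subspace of $L^2$, and the Hodge primitive is a compact operator on it. Hence $\mathcal H$ is sequentially continuous under weak $L^2$ convergence.

Enciso, Peralta-Salas and Torres de Lizaur [EPT] proved that every regular integral invariant of exact $C^1$ fields under volume-preserving diffeomorphisms is a function of $\mathcal H$; see [KPY] for smooth fields. Arnold [A1] identified $\mathcal H$ with the average asymptotic linking number of orbits and asked whether it is also invariant under volume-preserving *homeomorphisms*. The question appears in [A2, Problem 1973-23], [AK, Problem III.4.8] and [G, §1.4]. The difficulty is that orbit segments must be closed by short arcs before they can be linked, and a homeomorphism may wind these arcs arbitrarily often around nearby orbits.

### Previous results

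Gambaudo and Ghys [GG1] proved invariance for certain suspension flows, and Müller and Spaeth [MS] treated further flows without rest points. The best previous result is due to Edtmair and Seyfaddini [ES]. Using the extension of the Calabi homomorphism to homeomorphisms [CHMSS2], they proved invariance for all *nowhere vanishing* smooth fields. They record the case with zeros as open and announce future work on nondegenerate zeros. They add that "it is unclear whether sufficiently complicated singular sets may destroy topological invariance".

### New results

We answer the question in full.

**Theorem A.** *Let $X_1,X_2$ be exact Lipschitz vector fields on $(M_1,\mu_1)$ and $(M_2,\mu_2)$. If their flows are conjugate by an orientation- and volume-preserving homeomorphism, then $\mathcal H(X_1)=\mathcal H(X_2)$.*

The time parametrization need not be preserved, and the conclusion holds for each invariant part of the flow. To state this, recall that a surface transverse to a divergence-free field $X$ carries the *flux measure* $\nu=|\iota_X\mu|$. A *flux equivalence* from $X_1$ to $X_2$ is an orientation-preserving homeomorphism $h:M_1\to M_2$ that maps oriented orbits onto oriented orbits, and whose induced local maps between transversals preserve flux. A volume- and orientation-preserving conjugacy is a flux equivalence, because $\mu$ is the product of flux and time in a flow box. A *weight* is a bounded Borel function that is constant on orbits.

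**Theorem B.** *Let $h$ be a flux equivalence between divergence-free Lipschitz fields $X_1$ and $X_2$. Let $w_1$ be a weight for $X_1$, and put $w_2=w_1\circ h^{-1}$. If $w_1X_1$ is exact, then so is $w_2X_2$, and $\mathcal H(w_1X_1)=\mathcal H(w_2X_2)$.*

Theorem A follows by taking $w_1=1$.

**Corollary C.** *Let $h$ be a conjugacy as in Theorem A between exact fields $X_1,X_2$ on $(M,\mu)$.*

1. *If the fields are $C^1$, every regular integral invariant in the sense of [EPT] takes the same value on them.*
2. *If the fields are smooth and $M$ is a rational homology sphere, Arnold's asymptotic linking numbers satisfy $\lambda_{X_2}(h(x),h(y))=\lambda_{X_1}(x,y)$ for almost every $(x,y)$.*

*Proof.* Part 1 follows from Theorem A and [EPT]. For part 2, let $\mathcal I$ be the $\sigma$-algebra of invariant sets. By [V] and the mean ergodic theorem, $\lambda_X$ is the conditional expectation of the Gauss linking integrand with respect to $\mathcal I\otimes\mathcal I$. It is symmetric, and $\mathcal H(wX)=\iint w(x)w(y)\lambda_X(x,y)\,d\mu\,d\mu$. By Theorem B and polarization, $\lambda_{X_1}-\lambda_{X_2}\circ(h\times h)$ has integral zero on every product of invariant sets. Hence it vanishes almost everywhere. ∎

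We do not address Arnold's separate question of defining helicity for arbitrary continuous flows, which [ES] treats in the absence of rest points.

### The method

We replace the linking number by an invariant that hardly notices how orbits are closed. For a knot $K\subset S^3$ and $0<t\le1$, put
$$q_t(K)=\tau(K)+\Upsilon_K(t)/t,$$
where $\tau$ and $\Upsilon$ are the concordance invariants from knot Floer homology. We extend $q_t$ to an invariant $Q_t$ of null-homologous links in $M$. Inserting a pure braid on $k\le 1/(3t)$ strands changes $Q_t$ by at most $4k$, however complicated the braid is. In contrast, one full twist on $k\gg1/t$ parallel strands changes it by about $tk^2/4$.

If a link $L$ approximates $X$ with $n$ strands per unit of flux, we show that
$$Q_t(L)=\tfrac14\,tn^2\big(\mathcal H(X)+o(1)\big)\qquad\text{as }tn\to\infty .$$
This requires only bounds on length and total curvature. Orbits of a Lipschitz field turn at a bounded rate per unit time, even near zeros, so the zero set causes no difficulty. A flux equivalence changes a suitably chosen $L$ only by braids in thin columns. This changes $Q_t$ by $O(n)$, which is negligible.

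The idea of using invariants that are blind to small supports but satisfy a Weyl law comes from [CHMSS1, CHMSS2]. We use no results from those papers or from [ES]. Knot invariants of long orbits were related to helicity in [GG2, B1], and our cutting of links by band moves is in the spirit of [B2].

## 2. The link invariant

Links are oriented and tame, and band moves respect orientations. Two smooth pairs $(M,L)$ that are homeomorphic, preserving orientations, are diffeomorphic in the same sense [Mo, Mu]. Thus an invariant of smooth links depends only on the oriented homeomorphism type of the pair. A knot is *local* if it lies in a ball. We write $L\sqcup J$ for the union of $L\subset M$ with a link $J\subset S^3$ placed in a ball disjoint from $L$.

### 2.1. Input from knot Floer homology

Let $\mathbb F=\mathbb Z/2$. The knot Floer complex $\mathcal C(K)$ is finitely generated and free over $\mathbb F[U,V]$. It has a bigrading $(\mathrm{gr}_U,\mathrm{gr}_V)$ in which $U$ and $V$ have degrees $(-2,0)$ and $(0,-2)$. For rational $t\in(0,1]$ with denominator $m$, substitute $U=v^{2-t}$ and $V=v^t$. This gives a complex $\mathcal C_t(K)$ over $\mathbb F[v^{1/m}]$, graded by
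$$\mathrm{gr}_t=(1-t/2)\,\mathrm{gr}_U+(t/2)\,\mathrm{gr}_V .$$
The number $\Upsilon_K(t)$ is the largest degree of a homogeneous non-torsion homology class.

We use the following facts from [OSS]. The function $\Upsilon_K$ extends continuously to real $t$, defines a concordance homomorphism, and equals $-t\tau(K)$ for small $t$. For torus knots,
$$\Upsilon_{T_{k,k+1}}(t)=-i(i+1)-\tfrac12k(k-1-2i)t,\qquad i=\lfloor kt/2\rfloor .$$
With $u=kt/2$, this gives $t\,q_t(T_{k,k+1})=u^2-(u-i)^2-i$. Therefore
$$|q_t(T_{k,k+1})-tk^2/4|\le k/2. \tag{2.1}$$

The first lemma is a consequence of the bridge number bound of Juhász, Miller and Zemke. Related results appear in [FK, H].

**Lemma 2.1.** *If $K\subset S^3$ has bridge number $b$ and $tb<2$, then $q_t(K)=0$.*

*Proof.* The homology of $\mathcal C(K)/U$ is the sum of $\mathbb F[V]$ and a torsion module. By [JMZ, Corollary 1.9], the torsion is annihilated by $V^{b-1}$. So $\mathcal C(K)$ has a bihomogeneous basis $x,y_i,z_i$ such that
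$$\partial x\equiv0,\qquad \partial y_i\equiv V^{\ell_i}z_i \pmod U,\qquad 0\le\ell_i\le b-1 .$$

Let $t<2/b$ be rational, so that $\ell_it<2-t$. In $\mathcal C_t(K)$ the element $z_i'=v^{-\ell_it}\partial y_i$ is a homogeneous cycle, equal to $z_i$ modulo positive powers of $v$. Hence $x,y_i,z_i'$ is a basis. The $y_i$ and $z_i'$ span a subcomplex $\mathcal D$ with torsion homology.

The quotient by $\mathcal D$ has rank one, so its differential vanishes. Thus $\partial x$ is a cycle in $\mathcal D$, say $\partial x=\sum c_iz_i'$. Each $c_i$ is divisible by $v^{2-t}$. Therefore $x+\sum c_iv^{-\ell_it}y_i$ is a homogeneous cycle spanning a complement of $\mathcal D$, and $\Upsilon_K(t)=\mathrm{gr}_t(x)$. This is affine in $t$ and equals $-t\tau(K)$ for small $t$. The lemma follows by continuity. ∎

The next lemma lets us work in an arbitrary $M$. For the corresponding bound on $\tau$, see [HR].

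**Lemma 2.2.** *If local knots $J,J'\subset M$ cobound a connected oriented smooth surface $S\subset M\times[0,1]$ of genus $g$, then $|q_t(J)-q_t(J')|\le2g$.*

*Proof.* It suffices to prove $\Upsilon_{J'}(t)\ge\Upsilon_J(t)-tg$ for rational $t$. Symmetry and the limit $t\to0$ then bound each of the two terms of $q_t(J)-q_t(J')$ by $g$.

Fix a torsion spin$^c$ structure $\mathfrak s$ on $M$. Then $HF^\infty(M,\mathfrak s;\mathbb F)\ne0$. Indeed, the totally twisted group is $\mathbb Z[U,U^{-1}]$ with trivial action of $H^1(M)$ [OS1, Theorem 10.12], and Nakayama's lemma applies at the prime generated by $2$ and the augmentation ideal.

By the connected sum formula [OS2, Theorem 7.1], the complex of $(M,J,\mathfrak s)$ is the tensor product of $\mathcal C(J)$ with $CF^-(M,\mathfrak s)$, whose variable acts as $UV$. Make the substitution above and apply the Künneth theorem over $\mathbb F[v^{1/m}]$. The largest degree of a non-torsion class is then $\Upsilon_J(t)+d_0$, where $d_0$ is finite and independent of $J$.

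Decorate $S$ so that its $\mathbf w$-region is a strip from $J$ to $J'$ and its $\mathbf z$-region is the rest. Let $F$ be Zemke's cobordism map for the product spin$^c$ structure [Z1, Theorem A]. The Euler characteristic and signature of $M\times[0,1]$ vanish, as does the Poincaré dual of $S$. So $F$ has bidegree $(0,-2g)$ by [Z2, Theorem 1.4], and its $\mathrm{gr}_t$-degree is $-tg$.

By [Z1, Theorem C], the specialization $F|_{V=1}$ is the cobordism map on $CF^-$ of $M\times[0,1]$ with an arc joining its ends. This pair is diffeomorphic to a product, so that map is a homotopy equivalence. The mapping cone of $F$ is therefore acyclic at $U=V=1$, that is, at $v^{1/m}=1$. Matrix rank cannot increase under specialization, so the cone is acyclic over the field $\mathbb F(v^{1/m})$. Thus $F$ maps non-torsion classes to non-torsion classes, which proves the inequality. ∎

### 2.2. Definition and properties

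For nonempty null-homologous links $L,L'\subset M$, let $d(L,L')$ be the minimum of $-\chi(S)$ over oriented smooth cobordisms $S\subset M\times[0,1]$ from $L$ to $L'$ in which every component meets both ends. This is a pseudometric, and it is finite because the links bound connected Seifert surfaces. Define
$$Q(L)=Q_t(L)=\inf\{q_t(J)+d(L,J): J\text{ a local knot}\},\qquad Q(\emptyset)=0 .$$
Lemma 2.2 says that $q_t$ is $1$-Lipschitz on local knots. Hence $Q$ is finite, is $1$-Lipschitz for $d$, and equals $q_t$ on local knots. It depends only on $t$ and the oriented pair $(M,L)$.

**Proposition 2.3.** *The invariant $Q$ has the following properties.*

- **(Q1)** *A band move changes $Q$ by at most $1$. An unlink with $m$ components has $|Q|\le m$.*
- **(Q2)** *If $J\subset S^3$ has $m$ components, then $|Q(L\sqcup J)-Q(L)-Q(J)|\le2m$.*
- **(Q3)** *If $J\subset S^3$ has bridge number at most $b\le1/(3t)$, then $|Q(J)|\le b$.*
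- **(Q4)** *Inserting any pure braid on $k\le1/(3t)$ strands, each oriented either way, changes $Q$ by at most $4k$.*
- **(Q5)** *Inserting a positive or negative full twist on any number $k$ of coherently oriented strands changes $Q$ by $\pm tk^2/4$, with error at most $5k$.*

*Proof.* A band move gives a cobordism with $\chi=-1$, which proves (Q1).

For (Q2), we first show that $Q(L\#K)=Q(L)+q_t(K)$ for every knot $K\subset S^3$ and nonempty $L$. Given a cobordism from $L$ to a local knot $J$, tie $K$ into it along an arc from the relevant component of $L$ to $J$. This gives a cobordism from $L\#K$ to $J\#K$ with the same Euler characteristic. So $Q(L\#K)\le Q(L)+q_t(K)$. Applying this to $L\#K$ and the concordance inverse of $K$ gives equality. Now (Q2) follows by fusing $J$ into a knot with $m-1$ bands and, if $L$ is nonempty, joining it to $L$ with one more.

For (Q3), choose a height function with at most $b$ local maxima on $J$. Then $J$ has at most $b$ components. Fuse them by fewer than $b$ thin bands along monotone arcs. Each band adds at most four maxima, so the resulting knot has bridge number at most $5b<2/t$. Apply Lemma 2.1 and (Q1).

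Finally, the link obtained by inserting a pure $k$-braid $\beta$ in $L$ arises from $L\sqcup\widehat\beta$ by $k$ band moves, where $\widehat\beta$ is the closure. So the change in $Q$ is $Q(\widehat\beta)$, with error at most $3k$. Then (Q4) follows from (Q3). The closure of a positive full twist is $k-1$ band moves from $T_{k,k+1}$, so (2.1) and its mirror image give (Q5). ∎

## 3. Local estimates

In this section $C,C_0,c_0$ are universal positive constants.

**Lemma 3.1.** *A polygonal link $J\subset\mathbb R^3$ with $b$ edges satisfies $|Q(J)|\le C(b+tb^2)$.*

*Proof.* We use the cutting lemma of Chazelle and Friedman ([CF]; [Ma, Lemma 4.5.3]). Given $b$ lines in the plane and $1<s<b$, it subdivides the plane into at most $Cs^2$ possibly unbounded triangles, the interior of each meeting at most $b/s$ of the lines.

Perturb $J$ so that its projected edges lie on lines in general position, and apply the cutting lemma to these lines. Each closed triangle meets at most $m=b/s+9$ of them. Translate the diagram by a tiny generic vector, and then truncate and slightly shrink the triangles. We obtain disjoint convex polygons $\Delta_i$ that contain all vertices and crossings of the diagram, each meeting at most $m$ edges.

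Take a circle just outside $\Delta_i$. The diagram enters and leaves it equally often. A planar band move between adjacent strands of opposite direction removes two intersection points and creates no crossing. After at most $m$ such moves the diagram misses the circle.

Doing this for every $i$ turns $J$, by at most $Cs^2m$ band moves, into a split union of links $J_i$ and an unlink with at most $Cs^2m$ components. The link $J_i$ consists of at most $m$ segments over $\Delta_i$, closed by at most $m$ crossingless arcs outside it. Each closing arc can be drawn as two radial segments and a circular arc. So $J_i$ has bridge number at most $C_0m$, with $C_0\ge1$.

Suppose $t\le1/(54C_0)$ and put $s=6C_0tb<b$. If $s\le1$, the lemma follows directly from (Q3). Otherwise $C_0m\le1/(3t)$, and (Q1)–(Q3) give $|Q(J)|\le Cs^2m\le Ctb^2$.

If $t>1/(54C_0)$, smooth all crossings by band moves. This gives $|Q(J)|\le Cb^2\le Ctb^2$. ∎

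From now on, curves are piecewise regular and $C^{1,1}$, without cusps. For a Euclidean ball $B$ of radius $\rho$, put
$$\kappa(L,B)=\rho^{-1}\,\mathrm{length}(L\cap B)+\mathrm{curv}(L\cap B),$$
where curv is total curvature, including exterior angles at corners. Every closed curve has total curvature at least $2\pi$. The bridge number of a link in $\mathbb R^3$ is at most its total curvature divided by $2\pi$ [Mi].

**Lemma 3.2.** *Let $B$ be a Euclidean ball in a chart of $M$. Let $L,L'$ be null-homologous links that agree outside the concentric ball of half the radius.*

1. *If $\kappa(L,B),\kappa(L',B)\le b\le c_0/t$, then $|Q(L)-Q(L')|\le Cb$.*
2. *If both links are polygonal in $B$, with at most $b$ edges meeting $B$, then $|Q(L)-Q(L')|\le C(b+tb^2)$.*

*Proof.* In both cases some concentric sphere between the two balls meets $L$ transversally, away from corners, in $2k\le2b$ points. In case 1 this follows from the coarea formula. Half of these points are entry points and half are exit points.

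Project them radially to a small sphere about a generic interior point $o$, so that no three lie on a great circle and no two are antipodal. Match entry points with exit points by short great-circle arcs of minimal total length. These arcs are disjoint, since a crossing could be removed by a shorter matching. Project the arcs back and perform band moves along them.

This turns $L$ and $L'$ into $L_0\sqcup J$ and $L_0\sqcup J'$, with the same outer link $L_0$. Up to isotopy, each closing arc of $J$ or $J'$ consists of three segments in its planar sector with apex $o$: far outward, across, and back inward.

In case 1, the links $J,J'$ therefore have total curvature at most $Cb$, so (Q3) applies if $c_0$ is small. In case 2, they have at most $Cb$ edges, so Lemma 3.1 applies. They have at most $Cb$ components in both cases, and (Q1) and (Q2) finish the proof. ∎

For a framed link $K=K_1\cup\dots\cup K_m$ and $\mathbf k\in\mathbb N^m$, let $K(\mathbf k)$ consist of $k_i$ parallel copies of each sublink $K_i$.

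**Lemma 3.3.** *Suppose each $K_i$ is null-homologous, and let $\ell_{ij}$ be the linking number of $K_i$ with the push-off of $K_j$. Then*
$$\Big|Q(K(\mathbf k))-\frac t4\sum_{i,j}\ell_{ij}k_ik_j\Big|\le C_K\sum_ik_i ,$$
*where $C_K$ is independent of $t$ and $\mathbf k$.*

*Proof.* Each of the following operations on $K$ changes the expression inside the absolute value by $O(\sum k_i)$.

- Changing the framing of one component of $K_i$ by $\pm1$ inserts a full twist on $k_i$ strands and changes the quadratic form by $\pm k_i^2$. Apply (Q5).
- A crossing change between $K_i$ and $K_j$, possibly with $i=j$, changes the quadratic form by $\pm2k_ik_j$. It inserts a full twist on $k_i+k_j$ strands and opposite full twists on the two bundles. Apply (Q5) three times.
- A band move on $K_i$, with the framing isotoped to be normal to the band, preserves all the $\ell_{ij}$. It changes $K(\mathbf k)$ by $k_i$ band moves.

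Each $K_i$ bounds a connected Seifert surface, so band moves turn it into an unknot. In general position the bands miss the other sublinks, and isotopies cross them finitely often. Thus a finite sequence of these operations, depending only on $K$, produces a zero-framed unlink. For that link the estimate is (Q1). ∎

## 4. A Weyl law for helicity

Let $N$ be a compact subset of $M$ that misses a point $o$. By Whitehead's theorem [W], there is an orientation-preserving immersion $M\setminus\{o\}\to\mathbb R^3$. We use the induced flat metric. Choose $\rho_0>0$ so that balls of radius $10\rho_0$ centred in $N$ are Euclidean. Short straight segments and small translations are then well defined near $N$.

**Theorem 4.1.** *Let $L_j\subset N$ be links that are null-homologous in $M$. Let $n_j>0$ and $t_j\in(0,1]$ satisfy $r_j:=t_jn_j\to\infty$. Assume:*

1. *there is a constant $A$ such that $\kappa(L_j,B(x,\rho))\le An_j\rho^2$ for all $j$, all $x\in N$ and $1/r_j\le\rho\le\rho_0$;*
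2. *there is a bounded $2$-form $\omega$ such that $n_j^{-1}\int_{L_j}\beta\to\int_M\beta\wedge\omega$ for every smooth $1$-form $\beta$.*

*Then $\omega$ is exact, and*
$$\mathcal H(\omega)=\lim_{j\to\infty}\frac{4\,Q_{t_j}(L_j)}{t_jn_j^2}.$$

*Proof.* Fix $0<\delta<\rho_0/100$, take $j$ large, and drop the index $j$. Constants $C$ depend only on $A$, $M$, $N$ and the flat metric. Constants $C_\delta$ may also depend on $\delta$.

A *chord* from $p$ to a nearby point $p'$ is a three-edge polygonal path whose interior vertices are generic and very close to the points trisecting $[p,p']$. We allow $p=p'$. Genericity ensures that a new chord meets the curves already present only at its endpoints, and forms no cusp there.

**Step 1: replace $L$ by a polygon at scale $\delta$.** Choose a base point on each component of $L$. For $1/r\le\rho\le\delta$, divide the component, starting at that point, into $2^i$ arcs of equal length at most $\rho$, with $i\ge0$ minimal. Call these the *$\rho$-arcs*. Each $2\rho$-arc is a union of one or two $\rho$-arcs. A $\rho$-arc either has length greater than $\rho/2$ or is a closed curve. Hence assumption 1 gives
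$$\#\{\rho\text{-arcs meeting }B(x,50\rho)\}\le Cn\rho^2\qquad(x\in N). \tag{4.1}$$
Let $P_\rho$ be the link obtained by replacing every $\rho$-arc by a chord.

Cover $N$ by $C\rho^{-3}$ balls $B(x,\rho)$ with $x\in N$, and assign each arc to a ball containing its initial point. Pass from $L$ to $P_\rho$ one ball at a time. Each change takes place in some $B(x,4\rho)$. By (4.1) and assumption 1, every intermediate link has $\kappa\le Cn\rho^2$ on $B(x,8\rho)$.

Choose $\rho_1=2^{-i}\delta$ comparable to $r^{-1/2}$ and small enough that $Cn\rho_1^2\le c_0/t$. For large $r$ it lies in $[1/r,\delta]$. Lemma 3.2(1) gives
$$|Q(L)-Q(P_{\rho_1})|\le Cn/\rho_1 .$$

Pass from $P_\rho$ to $P_{2\rho}$ in the same way, one ball at a time, now using Lemma 3.2(2). This gives
$$|Q(P_\rho)-Q(P_{2\rho})|\le C\rho^{-3}(n\rho^2+tn^2\rho^4)=C(n/\rho+tn^2\rho).$$
Summing over the dyadic scales from $\rho_1$ to $\delta$ yields
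$$|Q(L)-Q(P_\delta)|\le Ctn^2(r^{-1/2}+\delta). \tag{4.2}$$

**Step 2: replace $P_\delta$ by a cable of a fixed link.** Fix a maximal $\delta$-separated set $\mathcal V\subset N$. Let $\mathcal E$ be the set of directed segments $[v,v']$ of length less than $3\delta$ with $v,v'\in\mathcal V$, allowing $v=v'$. Let $\mathcal Z\subset\mathbb N^{\mathcal E}$ consist of those $\xi$ for which $\sum\xi_e\,e$ is a null-homologous cycle in $M$. It is the intersection of $\mathbb N^{\mathcal E}$ with a subgroup of $\mathbb Z^{\mathcal E}$. So it is generated by its minimal nonzero elements $\xi^1,\dots,\xi^m$, which are finite in number by Dickson's lemma.

A link has *type $\xi$* if it is a union of chords, each junction is labelled by a point of $\mathcal V$ at distance less than $\delta$, and exactly $\xi_{[v,v']}$ chords run from label $v$ to label $v'$. The link $P_\delta$ has some type $\xi\in\mathcal Z$. Write $\xi=\sum k_i\xi^i$ with $k_i\in\mathbb N$. By (4.1),
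$$\sum_ik_i\le\sum_e\xi_e\le Cn/\delta .$$

Choose disjoint links $K_i$ of types $\xi^i$, depending only on $\delta$. They exist because incoming and outgoing segments can be paired at each $v$, and they are null-homologous. Frame them by a generic constant vector $u$. Realize $K(\mathbf k)$ by tiny translations in the direction $u$. It has type $\xi$, and after a further tiny translation it is disjoint from $P_\delta$.

Match the chords of $P_\delta$ with those of $K(\mathbf k)$, respecting labels. For each $v\in\mathcal V$ in turn, move all chord endpoints labelled $v$ to the corresponding endpoints in $K(\mathbf k)$. Use a new generic chord when only one end has moved, and use the chord of $K(\mathbf k)$ when both have. Every stage is a link of type $\xi$, and the change at $v$ takes place in $B(v,5\delta)$. By (4.1), at most $Cn\delta^2$ edges meet $B(v,10\delta)$. Lemma 3.2(2) therefore gives
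$$|Q(P_\delta)-Q(K(\mathbf k))|\le C(n/\delta+tn^2\delta).$$

Let $\Gamma$ be the cycle $\sum k_iK_i$, and put $\Lambda=\mathrm{lk}(\Gamma,\Gamma+\varepsilon u)$ for tiny $\varepsilon>0$. By Lemma 3.3,
$$|Q(P_\delta)-t\Lambda/4|\le Ctn^2\delta+C_\delta n. \tag{4.3}$$

**Step 3: compare $\Lambda$ with a helicity.** Count edges of $\Gamma$ with multiplicity. There are at most $Cn/\delta$ edges, and at most $Cn\delta^2$ come within $2\delta$ of a given one.

For almost every $y\in\mathbb R^3$ with $|y|\le\delta$, the difference $\mathrm{lk}(\Gamma,\Gamma+y)-\Lambda$ is the intersection number of $\Gamma$ with the chain swept out by translating $\Gamma+\varepsilon u$ to $\Gamma+y$. That chain has one parallelogram per edge. In general position an edge meets a parallelogram at most once, so
$$|\mathrm{lk}(\Gamma,\Gamma+y)-\Lambda|\le Cn^2\delta. \tag{4.4}$$

Let $\psi\le C\delta^{-3}$ be a smooth probability density on $\{|y|<\delta/2\}$ with compact support. Define a smooth $2$-form $\eta=\eta_{j,\delta}$ by
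$$\int_M\beta\wedge\eta=\frac1n\int\psi(y)\Big(\int_{\Gamma+y}\beta\Big)dy .$$
It is exact, since it annihilates closed forms. The length of $\Gamma$ in a $\delta$-ball is at most $Cn\delta^3$, so $\|\eta\|_\infty\le C$.

The flux of $n\eta$ through a $2$-chain is the $\psi$-average of the intersection numbers of that chain with the translates of $\Gamma$. Apply this to chains bounded by $\Gamma+y$, and take $\beta$ to be a primitive of $\eta$. We obtain
$$n^2\mathcal H(\eta)=\iint\psi(y)\psi(y')\,\mathrm{lk}(\Gamma+y,\Gamma+y')\,dy\,dy' .$$
Small translations preserve linking numbers. So (4.2)–(4.4) give
$$\Big|\frac{4Q(L)}{tn^2}-\mathcal H(\eta)\Big|\le C(r^{-1/2}+\delta)+\frac{C_\delta}{r}. \tag{4.5}$$

**Step 4: pass to the limit.** Both $L$ and $\Gamma+y$ differ from $\sum\xi_e\,e$ by a sum of at most $Cn/\delta$ loops of length at most $C\delta$. Each such loop bounds a disc of area at most $C\delta^2$. By Stokes' theorem,
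$$\Big|\int_M\beta\wedge\eta-\frac1n\int_L\beta\Big|\le C\delta\,\|d\beta\|_\infty .$$
Choose $\delta_j\to0$ so slowly that the preceding estimates apply and $C_{\delta_j}/r_j\to0$. The exact forms $\eta_{j,\delta_j}$ are uniformly bounded and, by assumption 2, converge weakly to $\omega$. Hence $\omega$ is exact and $\mathcal H(\eta_{j,\delta_j})\to\mathcal H(\omega)$. Now (4.5) proves the theorem. ∎

## 5. Proof of Theorem B

We use $h$ to identify the orbits of the two flows, and we write $w$ for both weights. A Borel union of nonconstant orbits has volume zero exactly when it meets every transversal in a set of zero flux. So the two flows have the same null sets of this kind. In particular, we may assume that $wX_1$ is not zero almost everywhere.

### 5.1. Making the fields vanish on a ball

Choose $o_1\in M_1$ and put $o_2=h(o_1)$. Let $\pi_i:M_i\to M_i$ be a smooth map that is radial in a chart about $o_i$ and is the identity outside that chart. Choose it to collapse a closed ball $B_i$ to its centre $o_i$ and to map $M_i\setminus B_i$ diffeomorphically onto $M_i\setminus\{o_i\}$.

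Since $\pi_i$ is homotopic to the identity, pullback by $\pi_i$ preserves the cohomology classes of smooth closed $2$-forms and the helicity of exact ones. The same holds for bounded forms, by regularization and dominated convergence.

Replace $\iota_{X_i}\mu_i$ and $w$ by their pullbacks, and $h$ by $\pi_2^{-1}h\pi_1$. The new fields are Lipschitz and vanish on $B_i$. The new $h$ is a flux equivalence from $M_1\setminus B_1$ to $M_2\setminus B_2$. On each compact subset it agrees with an orientation-preserving homeomorphism $M_1\to M_2$, so it preserves $Q$.

All nonconstant orbits now lie in $N_i=M_i\setminus\operatorname{int}B_i$. Fix flat metrics near the $N_i$ as in Section 4.

### 5.2. Truncating the weight

**Lemma 5.1.** *Let $E_1\subset E_2\subset\cdots$ be Borel unions of orbits such that $wX_1=0$ almost everywhere outside $\bigcup E_k$. For large $k$ there are weights $w^{(k)}$ vanishing outside $E_k$ such that $w^{(k)}X_1$ is exact and $\sup|w^{(k)}-w1_{E_k}|\to0$. In particular, $w^{(k)}X_i\to wX_i$ in $L^2$ for $i=1,2$.*

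*Proof.* For any weight $f$, the form $f\iota_{X_1}\mu_1$ is closed; denote its class by $[f]\in H^2(M_1;\mathbb R)$. The classes of weights vanishing outside $E_k$ form an increasing sequence of subspaces, which stabilizes at some $k_0$. The classes $[w1_{E_k}]$ lie in this subspace and tend to $[w]=0$. Using a basis, choose weights $f_k$ vanishing outside $E_{k_0}$ with $[f_k]=[w1_{E_k}]$ and $\sup|f_k|\to0$. Put $w^{(k)}=w1_{E_k}-f_k$. ∎

### 5.3. Boxes

Near a point where $X_i\neq0$, choose Euclidean coordinates $(p,z)\in\mathbb R^2\times\mathbb R$ with $dz(X_i)>0$. Let $\Psi_i(p,z)$ be the point at height $z$ on the local orbit through $(p,0)$. This is a bi-Lipschitz chart. If $h$ maps a chart $\Psi_1$ into a chart $\Psi_2$, then
$$h\Psi_1(p,z)=\Psi_2\big(g(p),\zeta(p,z)\big),$$
with $\zeta$ strictly increasing in $z$.

A *box* is a set $\Psi_1(D\times[z_-,z_+])$ in such a chart, where the *base* $D$ is a closed square and
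$$\zeta_-:=\max_D\zeta(\cdot,z_-)\ <\ \zeta_+:=\min_D\zeta(\cdot,z_+). \tag{5.1}$$
For each box fix $z_1\in(z_-,z_+)$ and $z_2\in(\zeta_-,\zeta_+)$, and put
$$\sigma_1(p)=\Psi_1(p,z_1),\qquad\sigma_2(p)=\Psi_2(g(p),z_2).$$
These maps embed $D$ in planar transversals, inside the box and its image respectively. By hypothesis they pull back the two flux measures to the same measure $\nu$ on $D$.

Up to a null set, $\{X_1\ne0\}$ is a countable union of boxes with disjoint interiors. To see this, split it up to a null set into disjoint open subsets of charts, and split these into dyadic cubes in the chart coordinates. Then subdivide the base of each cube until (5.1) holds.

By Lemma 5.1 and the continuity of $\mathcal H$, we may assume that $w$ vanishes on all orbits that miss the interiors of a fixed finite family of these boxes. Put $W=\sup|w|+1$. From now on, constants $C$ may depend on the fields, the flat metrics, $w$ and this finite family. They do not depend on the large integer $r$ that we now choose.

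### 5.4. Closing the orbits

Subdivide the bases into finitely many squares $D$ with
$$\nu(D)\le\frac1{4Wr}. \tag{5.2}$$
Call the resulting boxes *columns*. Each keeps the data $\Psi_i,\sigma_i,\zeta_\pm$ of its parent. The total flux of the bases is unchanged, so $\sum_D\nu(D)\le C$.

By continuity, the interiors of the column bases are covered by countably many open sets $R_k$ with the following properties. Each $R_k$ lies in the base of one column, and comes with a number $\varepsilon_k>0$ and Euclidean balls $O_{k,i}\subset M_i$ of diameter at most $1/r$ such that:

- $O_{k,1}$ and $h^{-1}(O_{k,2})$ lie in the interior of the column;
- all heights in $O_{k,2}$ lie in $(\zeta_-,\zeta_+)$;
- for $p\in R_k$, the orbit segment through $\sigma_i(p)$ between heights $z_i\pm\varepsilon_k$ lies in $O_{k,i}$ and has length at most $1/r$.

Let $E_k$ be the union of the orbits that meet $\sigma_1(R_1\cup\dots\cup R_k)$, with $E_0=\emptyset$. Lemma 5.1 gives an index $k_*$ and a weight $w'$ vanishing outside $E_{k_*}$ such that $w'X_1$ is exact, $|w'|\le W$, and $\|(w'-w)X_i\|_{L^1}\le1/r$ for $i=1,2$. Put
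$$S_k=\{p\in R_k:\sigma_1(p)\notin E_{k-1}\},\qquad S=S_1\cup\dots\cup S_{k_*}.$$
Each orbit in $E_{k_*}$ meets exactly one of the sets $\sigma_1(S_k)$.

By Poincaré recurrence, the first return map $P:S\to S$ is defined almost everywhere. It is the same for the two flows, and it preserves $\nu$, $w'$ and each $S_k$. Let $T_i$ be the return time for the flow $\phi_i^s$ of $X_i$. Kac's formula says that, for bounded Borel $f$,
$$\int_S\int_0^{T_i(p)}f\big(\phi_i^s\sigma_i(p)\big)\,ds\,d\nu(p)=\int_{E_{k_*}}f\,d\mu_i . \tag{5.3}$$
In particular, $T_i$ is integrable.

For $p\in S_k$ define a loop $\gamma_i(p)\subset M_i$ as follows. Take the orbit segment from $\sigma_i(p)$ to its first return $\sigma_i(Pp)$. Delete its initial piece, up to height $z_i+\varepsilon_k$, and its final piece, from height $z_i-\varepsilon_k$ on. Join the two ends by a straight segment in $O_{k,i}$. This *closing segment* is strictly increasing in height.

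We need four estimates on these loops.

**(a) Geometry.** Along an orbit, $|\ddot x|\le\mathrm{Lip}(X_i)\,|\dot x|$. So the unit tangent turns at rate at most $\mathrm{Lip}(X_i)$, however small $X_i$ is. Let $B$ be a ball centred in $N_i$, of radius $\rho\in[1/r,4\rho_0]$. Then $\kappa(\gamma_i(p),B)$ is at most
$$F_{i,B}(p):=\frac C\rho\int_0^{T_i(p)}1_B\big(\phi_i^s\sigma_i(p)\big)\,ds+C\,1_{2B}\big(\sigma_i(p)\big).$$
The points $\sigma_i(p)$ lie on finitely many planar transversals that do not depend on $r$. Together with (5.3), this gives $\int_SF_{i,B}\,d\nu\le C\rho^2$.

**(b) Currents.** The deleted pieces and the closing segments have length at most $1/r$. By (5.3), for every continuous $1$-form $\beta$ on $M_i$,
$$\Big|\int_Sw'(p)\int_{\gamma_i(p)}\beta\;d\nu-\int_{M_i}w\,\beta(X_i)\,d\mu_i\Big|\le\frac Cr\|\beta\|_\infty .$$

**(c) Homology.** We have $\int_Sw'(p)\,[\gamma_1(p)]\,d\nu=0$ in $H_1(M_1;\mathbb R)$. Indeed, let $\beta$ be a smooth closed $1$-form, with primitive $f_k$ on $O_{k,1}$. For $p\in S_k$, its integrals over $\gamma_1(p)$ and over the full return segment differ by $f_k(\sigma_1(p))-f_k(\sigma_1(Pp))$. This difference has integral zero against the $P$-invariant measure $w'\nu$. By (5.3), what remains is $\int w'\beta(X_1)\,d\mu_1$, which vanishes by exactness.

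**(d) Strands.** Let $m_D(p)$ be the number of passages of $\gamma_1(p)$ through the column with base $D$. Applying (5.3) to thin flow boxes over $\sigma_1(D)$ gives $\int_Sm_D\,d\nu\le\nu(D)$.

### 5.5. Two links

Put $a=\int_S|w'|\,d\nu$, which is positive for large $r$. Choose independent points $p_1,p_2,\dots$ with law $|w'|\nu/a$. For a large integer $n$, take the loops $\gamma_i(p_l)$ with $l\le an$, oriented by the sign of $w'(p_l)$. For each $\nu$-integrable $F$, the law of large numbers gives, almost surely,
$$\frac1n\sum_{l\le an}F(p_l)\longrightarrow\int_SF\,|w'|\,d\nu . \tag{5.4}$$

We next correct the homology class. Let $G\subset H_1(M_1;\mathbb Z)$ be generated by the classes that $[\gamma_1(p)]$ takes on sets of positive measure. Finitely many of these classes generate $G$. For each of them, choose a set of positive measure on which it is attained and on which $T_1,T_2$ are bounded.

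The total class of the sampled loops lies almost surely in $G$. By (c) and (5.4), its image in real homology is $o(n)$. Its word length in the chosen generators is therefore $o(n)$. Cancel it by adding $o(n)$ suitably oriented loops, using random points of the chosen sets and the same points for $i=1,2$. The added loops do not affect the limits (5.4) for the quantities in (a), (b) and (d).

Almost surely, all the points used lie on distinct orbits, and these orbits miss the lateral boundaries of the columns. Replace every closing segment by a generic chord, so close to it that the chord stays in $O_{k,i}$, is increasing in height, and preserves estimates (a) and (b). We obtain embedded links $L_1\subset N_1$ and $L_2\subset N_2$, and $L_1$ is null-homologous.

For fixed $r$, there is a finite family of balls centred in $N_i$ such that every ball $B(x,\rho)$ with $x\in N_i$ and $1/r\le\rho\le\rho_0$ lies in a member of radius at most $4\rho$. Also fix, independently of $r$, a dense sequence of continuous $1$-forms on each $M_i$. Apply (5.4) to finitely many functions, and take $n=n_r\ge r$ large. We obtain links with
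$$\kappa(L_i,B(x,\rho))\le Cn\rho^2\qquad(x\in N_i,\ 1/r\le\rho\le\rho_0), \tag{5.5}$$
$$\Big|\frac1n\int_{L_i}\beta-\int_{M_i}w\,\beta(X_i)\,d\mu_i\Big|\le\frac Cr\|\beta\|_\infty\quad\text{for the first $r$ forms }\beta, \tag{5.6}$$
$$k_D\le\tfrac43\,Wn\,\nu(D)\qquad\text{for every column}, \tag{5.7}$$
where $k_D$ is the number of strands of $L_1$ in the column with base $D$.

Set $t=r/n$. By (5.2) and (5.7),
$$k_D\le\frac1{3t},\qquad\sum_Dk_D\le Cn. \tag{5.8}$$

### 5.6. Comparing the links

**Lemma 5.2.** *Up to an orientation-preserving homeomorphism of $M_1$, the link $h^{-1}(L_2)$ is obtained from $L_1$ by inserting a pure braid on the $k_D$ strands of each column.*

*Proof.* The links $L_1$ and $h^{-1}(L_2)$ agree outside the columns and near their boundaries. In a column, each consists of $k_D$ arcs from bottom to top. These arcs join the same pairs of points and avoid the lateral boundary.

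Use the coordinates $(p,z)$ given by $\Psi_1$. The arcs of $L_1$ are monotone in $z$, so they form a braid. The arcs of $h^{-1}(L_2)$ are vertical, except for the preimages of closing chords. Those are monotone in $\zeta$ and lie in a set $\{\zeta'\le\zeta\le\zeta''\}$ with $\zeta_-<\zeta'<\zeta''<\zeta_+$.

Every vertical segment of the column crosses this whole range of $\zeta$. So there is a continuous function $\tilde z(p,z)$, strictly increasing in $z$ from $z_-$ to $z_+$, that depends only on $\zeta$ where $\zeta'\le\zeta\le\zeta''$. For example, take it piecewise linear in $\zeta$ on each vertical segment. Interpolate linearly between $\tilde z$ and $z$ over a collar of $\partial D$ that misses the links.

Then $(p,z)\mapsto(p,\tilde z)$ is a homeomorphism of the column that fixes its boundary. It takes the arcs of $h^{-1}(L_2)$ to a braid. Two braids joining the same pairs of points differ, up to isotopy relative to the boundary, by the insertion of a pure braid. ∎

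In particular, $L_2$ is null-homologous. We have no control over the braids in Lemma 5.2, but (Q4) and (5.8) give
$$|Q_t(L_1)-Q_t(L_2)|\le4\sum_Dk_D\le Cn. \tag{5.9}$$

Now let $r\to\infty$. By (5.5), the lengths of the $L_i$ are at most $Cn$. So (5.6) implies that $n^{-1}\int_{L_i}\beta\to\int\beta\wedge w\,\iota_{X_i}\mu_i$ for every smooth $\beta$. Both sequences of links therefore satisfy the assumptions of Theorem 4.1, with the same $n$ and $t$. That theorem shows that $wX_2$ is exact. Since $tn^2=rn$, it also gives, with (5.9),
$$|\mathcal H(wX_1)-\mathcal H(wX_2)|=\lim_{r\to\infty}\frac{4\,|Q_t(L_1)-Q_t(L_2)|}{rn}\le\lim_{r\to\infty}\frac Cr=0 .$$
This proves Theorem B, and with it Theorem A. ∎
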